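\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{mathpazo,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Euclidean Max-Cut in fixed dimension\\ is solvable in polynomial time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euclidean Max-Cut problem asks to split $n$ points of $\mathbb{R}^d$ into two parts so that the total distance between the parts is as large as possible. It is NP-hard when $d$ is unbounded and polynomial on the line. Its complexity has been open for every fixed $d\ge 2$. We prove the following, using an embedding of Aman, Karthik C.~S., and Punna [ESA'24] for the lower bounds.
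\begin{itemize}
\item Euclidean Max-Cut can be solved exactly in time $n^{\poly(d)}$ on the real RAM. A Turing machine can list $n^{\poly(d)}$ cuts that include every optimal one. Under ETH, the exponent cannot be $o(d/\log d)$.
\item Max-Cut can be solved exactly in time $n^{2^{O(\Delta)}}$ in metrics of doubling dimension $\Delta$. Under ETH, the exponent cannot be $2^{o(\Delta)}$.
\item For every fixed $k$ and fixed dimension, $k$-min-sum clustering (equivalently, Max-$k$-Cut) can be solved exactly in quasi-polynomial time.
\end{itemize}
\end{abstract}

\section{Introduction}
Given a set $X$ of $n$ points in $\mathbb{R}^d$, the Euclidean Max-Cut problem asks for a partition $X=A\dot\cup B$ that maximizes $\sum_{x\in A,y\in B}\|x-y\|$. The same partition minimizes the total distance inside the parts, so this is also the case $k=2$ of $k$-min-sum clustering. The problem is a standard test case for approximation schemes \cite{FK98,Ind99,FKKR03,KLRSZ26} and for geometric streaming algorithms \cite{CJK23,MW25}.

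Much less is known about solving it exactly. It is NP-hard in general metrics \cite{FK98} and in Euclidean space of unbounded dimension \cite{AKP14,AKP24}. Karpinski, Lingas, and Sledneu, who described the exact complexity of geometric cuts as a longstanding open problem, gave polynomial time algorithms for the line and for tree metrics \cite{KLS12a,KLS12b}. They left all higher dimensions open. To our knowledge, the best exact algorithms for the plane have been the exponential time ones inherited from general Max-Cut \cite{Wil05,AKP24}.

\paragraph{Complexity in Fixed Dimension.}
For 2-means, fixed dimension is easy. Optimal clusters are separated by a hyperplane, which leaves $n^{O(d)}$ candidates \cite{IKI94}. Maximum cuts have no such property. Already on the line, a large tight group of points with one distant point on each side is best cut by putting the two distant points together. In general, the boundary between the parts is the zero set of a signed sum of $n$ distance functions, and the signs are the unknowns.

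\begin{center}
\textit{Is Euclidean Max-Cut solvable in polynomial time in the plane?\\ Is it solvable in polynomial time in every fixed dimension?}
\end{center}

Our main result answers both questions positively.

\begin{theorem}\label{thm:euclid}
Euclidean Max-Cut on $n$ points in $\mathbb{R}^d$ can be solved exactly and deterministically in time $n^{\poly(d)}$ on the real RAM. If the coordinates are $L$-bit integers, then a Turing machine can compute, in time $n^{\poly(d)}\cdot\poly(L)$, a list of $n^{\poly(d)}$ cuts containing every maximum cut, as well as a cut whose weight is within $2^{-L}$ of the maximum.
\end{theorem}

For integer inputs, real arithmetic is thus needed only to compare the weights of the listed cuts, which are sums of square roots. The same issue arises for Euclidean shortest paths and matchings. It disappears when distances are rational, as in the $\ell_1$ and $\ell_\infty$ norms, and the next theorem covers these norms in every fixed dimension.

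\begin{theorem}\label{thm:doubling}
Given $\Delta\ge1$ and an $n$-point metric of doubling dimension at most $\Delta$ with $L$-bit rational distances, a maximum cut can be found deterministically in time $n^{2^{O(\Delta)}}\cdot\poly(L)$.
\end{theorem}

Neither theorem restricts the ratio between the largest and the smallest distance. Our exponent in Theorem~\ref{thm:euclid} is $\tilde O(d^{11})$, and we have not tried to optimize it. Under the Exponential Time Hypothesis (ETH), the exponents in both theorems are optimal up to a polynomial (Theorem~\ref{thm:lower}).

\paragraph{Connection to 2-means Problem.}
Aman, Karthik C.~S., and Punna \cite{AKP24} treat Max-Cut and Euclidean 2-clustering as two forms of one problem. They embed graphs as point sets, and they carry an algorithm for Max-Cut over to 2-means by guessing the cluster sizes. Their embedding gives our lower bounds. For the upper bounds we show that a maximum cut shares the property that makes 2-means easy in fixed dimension: it can be recovered from $O(\log n)$ bits.

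The key tool is Lemma~\ref{lem:split}. Inside any two point sets of equal size, it finds two pieces that are much farther from each other than their own points are. Apart from a case dominated by outliers, its Euclidean proof bounds this advantage from below by the squared distance between the centroids of the pieces, that is, by what 2-means saves by separating them. It follows that a maximum cut cannot have many nearly indifferent points on both sides, since swapping two such pieces would improve it. A coarse sketch of the undecided points therefore reveals the side of many of them.

This suggests $O(\log n)$ rounds of guessing a sketch. However, naming the location and scale of each sketch takes about $\log n$ bits, which is too expensive. The main step of our proof is to describe each location relative to the previous one, so that the total cost telescopes to $O(\log n)$ bits.

Guessing a sample, placing the points whose side is clear, and then treating the rest is a familiar plan in approximation schemes \cite{FKKR03,KS09,KSS10}. Our sketch is a standard kind of 1-median coreset (compare \cite{HJLW18}). What is new is that, for Max-Cut, this plan reaches the exact optimum with polynomially many guesses.

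\paragraph{Connection to $k$-min-sum Problem.}
The swapping argument also applies to more than two clusters, with a weaker runtime.

\begin{theorem}\label{thm:k}
The $k$-min-sum problem can be solved exactly in time $n^{\poly(k,d)\log^2n}$ in $\mathbb{R}^d$ on the real RAM, and in time $n^{k^62^{O(\Delta)}\log^2n}\cdot\poly(L)$ in the setting of Theorem~\ref{thm:doubling}.
\end{theorem}

We do not obtain polynomial time for $k\ge3$. We also do not settle the Euclidean bisection problems raised in \cite{KLS12a}. Remark~\ref{rem:bisection} shows that bounded doubling dimension alone does not make Max-Bisection easy.

\begin{center}
\textit{Are 3-min-sum and Max-Bisection solvable in polynomial time in the plane?}
\end{center}

\paragraph{Organization of the Paper.}
Section~\ref{sec:prelim} sets up notation and states the splitting lemma, whose proof is in Appendix~\ref{app:split}. Section~\ref{sec:lower} gives the lower bounds. Section~\ref{sec:algo} proves Theorems~\ref{thm:euclid} and~\ref{thm:doubling}, and Section~\ref{sec:k} proves Theorem~\ref{thm:k}.

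\section{Preliminaries}\label{sec:prelim}
Throughout, $X$ is a metric space on $n\ge2$ distinct points, $|xy|$ is the distance between $x$ and $y$, and $\delta>0$ is the smallest distance. Logarithms are to base 2. For $C,S,T\subseteq X$, let
\[
\phi_C(y):=\sum_{z\in C}|yz|,\qquad w(S,T):=\sum_{y\in S}\phi_T(y),\qquad w(C):=\tfrac12w(C,C).
\]
Summing triangle inequalities gives, for all $x,y\in X$,
\begin{align}
\big|\phi_C(y)-|C|\cdot|xy|\big|&\le\phi_C(x),\label{eq:t1}\\
w(C)&\le|C|\cdot\phi_C(y).\label{eq:t2}
\end{align}

\subsection{Problem Definitions}
\paragraph{Max-Cut problem.} A \emph{cut} of $X$ is a partition $X=A\dot\cup B$, and its \emph{weight} is $w(A,B)$. The task is to find a cut of maximum weight. In \emph{Max-Bisection} we also require $|A|=|B|$. In a graph, the weight of a cut is the number of edges that cross it.

\paragraph{$k$-min-sum problem.} The task is to partition $X$ into $C_1,\ldots,C_k$, where $k\le n$, so as to minimize $\sum_iw(C_i)$. In an optimal solution, each pair $(C_i,C_j)$ with $i\ne j$ is a maximum cut of $C_i\cup C_j$.

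\subsection{Low-Dimensional Metrics}
The space $X$ has \emph{doubling dimension} at most $\Delta$ if every ball is covered by at most $2^\Delta$ balls of half the radius. We always take $\Delta\ge1$. For subsets of $\mathbb{R}^d$, under any norm, one can take $\Delta=O(d)$. Let $N_r$ be the \emph{$r$-net} built greedily in a fixed order: its points are more than $r$ apart, and every point of $X$ is within $r$ of one of them. Applying the doubling property repeatedly shows that
\begin{equation}\label{eq:pack}
\text{a ball of radius $R\ge r$ contains at most $(4R/r)^\Delta$ points of $N_r$.}
\end{equation}

For disjoint $S,T\subseteq X$, let $\gain(S,T):=w(S,T)-w(S)-w(T)$. For $0<\kappa\le1$, we call $X$ \emph{$\kappa$-splittable} if, for all disjoint $S,T\subseteq X$ with $|S|=|T|$, there are $S'\subseteq S$ and $T'\subseteq T$ with
\[
\gain(S',T')\ge\kappa\cdot w(S,T).
\]

\begin{lemma}\label{lem:split}
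Every finite subset of Euclidean $\mathbb{R}^d$ is $10^{-6}d^{-3}$-splittable. Every finite metric of doubling dimension at most $\Delta$ is $2^{-O(\Delta)}$-splittable.
\end{lemma}

We postpone the proof to Appendix~\ref{app:split}.

\subsection{Computational Hardness of Max-Cut on Graphs}
The sparsification lemma and the classical linear size reductions give the following.

\begin{theorem}[\cite{IPZ01,GJS76}]\label{thm:eth}
Max-Cut on simple graphs $G=(V,E)$ is NP-hard. Under ETH, it cannot be solved in time $2^{o(|V|+|E|)}$.
\end{theorem}

\section{Reduction from Max-Cut on Graphs to Euclidean Max-Cut}\label{sec:lower}
We first record how the runtime has to depend on the dimension. The reduction is the signed incidence embedding of \cite{AKP24}, padded so that it applies to irregular graphs.

\begin{theorem}\label{thm:lower}
Under ETH, the exponent of $n$ cannot be improved to $o(d/\log d)$ in Theorem~\ref{thm:euclid}, nor to $2^{o(\Delta)}$ in Theorem~\ref{thm:doubling}, on a Turing machine.
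\end{theorem}

\paragraph{Construction.} We are asked whether a graph $G=(V,E)$ on $N$ vertices has a cut with at least $c$ edges. Let $H$ consist of two disjoint copies of $G$, with the edges oriented arbitrarily. Each vertex $v$ of $H$ becomes a point $p_v$. There is one coordinate per edge, in which the tail has $+1$, the head has $-1$, and all other points have $0$. Each $v$ also has four private coordinates, holding integers whose squares sum to $N-\deg(v)$. These exist by Lagrange's theorem and can be found by exhaustive search. Thus $n=2N$ and $d=2|E|+8N$. Let $\alpha:=\sqrt{2N}$ and $\beta:=\sqrt{2N+2}-\alpha$.

\begin{claim}
A cut $(A,B)$ crossed by $h$ edges of $H$ has Euclidean weight $\alpha|A||B|+\beta h$.
\end{claim}
\begin{proof}
Every point has squared norm $N$. For $u\ne v$, the inner product $\langle p_u,p_v\rangle$ is $-1$ if $uv$ is an edge and $0$ otherwise. The distance is $\alpha+\beta$ in the first case and $\alpha$ in the second.
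\end{proof}

\paragraph{Completeness.} Given a cut of $G$ with at least $c$ edges, use it in the first copy and its mirror image in the second. This is a bisection, and its weight is at least $\alpha N^2+2\beta c$.

\paragraph{Soundness.} If $G$ has no such cut, then $h\le2(c-1)$ and $|A||B|\le N^2$ for every cut, so every weight is at most $\alpha N^2+2\beta c-2\beta$.

\medskip
As $\beta\ge1/\sqrt{2N+2}$, the two cases are distinguished by $O(\log N)$ bits of precision, also after rounding the distances up to that precision. Since $n\le d$, we have $n^{o(d/\log d)}=2^{o(N+|E|)}$. Since every $n$-point metric has doubling dimension at most $\Delta=\log n$, we have $n^{2^{o(\Delta)}}=2^{o(N)}$. Theorem~\ref{thm:lower} now follows from Theorem~\ref{thm:eth}.

\begin{remark}\label{rem:bisection}
Max-Bisection is NP-hard in doubling dimension 2. Number the vertices of $H$ from $1$ to $2N$, and let $|uv|:=4^u+4^v$ for $u\neq v$, plus $1$ if $uv$ is an edge. A ball of radius $r$ with more than one point contains only points with $4^u\le r$. Those with $4^u\le r/16$ lie in one ball of radius $r/2$, and there are at most two others. A bisection crossed by $h$ edges has weight $N\sum_u4^u+h$, so the argument above applies.
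\end{remark}

\section{An $n^{\poly(d)}$ runtime Algorithm for Euclidean Max-Cut}\label{sec:algo}
Both main theorems follow from one statement about splittable metrics.

\begin{theorem}\label{thm:list}
Let $X$ be $\kappa$-splittable with doubling dimension at most $\Delta$, and let $\eps:=\kappa/10^4$. Given $X$, $\kappa$, and $\Delta$, one can compute a list that contains every cut whose weight is within $\eps\delta$ of the maximum, using
\[
n^{O(\kappa^{-3}\Delta^2\log^2(2/\kappa))}
\]
arithmetic operations and comparisons. For rational inputs, the runtime on a Turing machine obeys the same bound times a polynomial in the input length.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:euclid} and~\ref{thm:doubling}]
For Theorem~\ref{thm:doubling} and the real RAM statement, combine Theorem~\ref{thm:list} with Lemma~\ref{lem:split} and return the heaviest listed cut.

Now let $X\subseteq\mathbb{Z}^d$, so that $\delta\ge1$, and let $\kappa:=10^{-6}d^{-3}$. Round every distance up to a multiple of $\tau:=2^{-L}\kappa/(10^5n^2)$. Rounding up preserves the triangle inequality. It changes distances by a factor of at most 2, so the doubling dimension remains $O(d)$. For disjoint $S,T$, both $w(S,T)$ and $\gain(S,T)$ change by at most $n^2\tau\le\kappa/10^5$. Hence the rounded metric is $\kappa/2$-splittable, and every maximum cut of $X$ is within $\kappa/10^5$ of the rounded maximum. Theorem~\ref{thm:list}, applied to the rounded metric, lists all these cuts. The listed cut of largest rounded weight is within $n^2\tau\le2^{-L}$ of the true maximum.
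\end{proof}

To prove Theorem~\ref{thm:list}, fix a cut $(A^*,B^*)$ whose weight is within $\eps\delta$ of the maximum. Both of its sides are nonempty. We describe a deterministic \emph{decoder} that recovers this cut from a short string of \emph{advice}. The algorithm runs the decoder on all short strings.

\subsection{The Decoder}
Let $U:=\frac12(\phi_{A^*}-\phi_{B^*})$. The \emph{margin} $m(y)$ is $U(y)$ for $y\in B^*$ and $-U(y)$ for $y\in A^*$. Moving $y$ alone to the other side changes the weight by $-2m(y)$. If we move $S\subseteq B^*$ and $T\subseteq A^*$ together, then pairs inside $S\cup T$ keep their status, so the change is $2\gain(S,T)-2\sum_{y\in S\cup T}m(y)$. Therefore
\begin{equation}\label{eq:swap}
\gain(S,T)\le\eps\delta+\sum_{y\in S\cup T}m(y)\qquad\text{for all }S\subseteq B^*,\ T\subseteq A^*.
\end{equation}
For a maximum cut this holds without the term $\eps\delta$. Taking a single point gives $m(y)\ge-\eps\delta$, and so
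\begin{equation}\label{eq:sign}
U(y)>\eps\delta\ \Longrightarrow\ y\in B^*,\qquad\qquad U(y)<-\eps\delta\ \Longrightarrow\ y\in A^*.
\end{equation}

The advice begins with $|B^*|$ and with a point of smallest margin on each side. We call these two points the \emph{pivots}. The decoder maintains a set $F$ of \emph{free} points, initially $X$. To \emph{fix} a point is to remove it from $F$ and record its side. Pivots stay free until the decoder stops. Write $A:=A^*\cap F$, $B:=B^*\cap F$, $a:=|A|$, and $b:=|B|$. The decoder always knows $a$ and $b$.

The decoder works in rounds. The side with fewer free points at the start of a round is \emph{active}, with ties broken in a fixed way. By symmetry we describe a round in which $B^*$ is active, and we write $x$ for its pivot. The decoder can compute
\[
g:=\tfrac12\phi_X-\phi_{B^*\setminus F},\qquad\text{which satisfies}\qquad U=g-\phi_B.
\]

\paragraph{Step 1: Cleaning.} As long as some free non-pivot $y$ has $g(y)>g(x)+b|xy|+\delta$, fix $y$ to $B^*$ and update $g$ and $b$. This is correct by \eqref{eq:sign}, since \eqref{eq:t1} gives
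\[
U(y)\ge g(y)-b|xy|-\phi_B(x)>U(x)+\delta\ge(1-\eps)\delta.
\]
From now on, $A,B,a,b,g$ denote the values after Step 1, and $M:=\phi_B(x)$. We still have $b\le a$. By \eqref{eq:t1}, every $y\in B$ has $m(y)=g(y)-\phi_B(y)\le g(x)+\delta+M$.

\paragraph{Step 2: Stopping.} If $b=1$, then $B=\{x\}$ and the decoder stops. Otherwise $w(B)\ge\delta$, and $\phi_B\ge\delta$ everywhere. One bit of advice now says whether $m(x)>3M$. Suppose that it is. By \eqref{eq:t1}, the value $g(y)-b|xy|$ is within $M$ of $U(y)$. It exceeds $2M$ on $B$, because $x$ has the smallest margin, and it is at most $M+\eps\delta<2M$ on $A$. So $B$ consists of the $b$ free points with the largest values, and the decoder stops.

If the decoder does not stop, we call the round \emph{full}. In a full round, $g(x)=M+m(x)$ gives
\begin{equation}\label{eq:full}
M/2\le g(x)\le4M\qquad\text{and}\qquad m(y)\le6M\quad\text{for all }y\in B.
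\end{equation}

\paragraph{Step 3: Sketching.} The advice describes a \emph{sketch} of $B$, which is a function $f$ with $|f-\phi_B|\le\eps\phi_B$ on $X$. The decoder fixes every free non-pivot $y$ with $|g(y)-f(y)|>3\eps f(y)$, all at once. It goes to $B^*$ if $g(y)>f(y)$, and to $A^*$ otherwise. Since $U$ is within $\eps\phi_B$ of $g-f$, we have
\begin{equation}\label{eq:fixed}
\begin{aligned}
|U(y)|&>\eps\phi_B(y)&&\text{if $y$ is fixed in this step,}\\
|U(y)|&\le5\eps\phi_B(y)&&\text{if $y$ is a non-pivot that stays free.}
\end{aligned}
\end{equation}
In the first case $U(y)$ has the sign of $g(y)-f(y)$, so the step is correct by \eqref{eq:sign}.

\subsection{The Number of Rounds}
For a set $C$ that contains the pivot $x$ and has at least two points, define
\[
D(C):=\frac{\phi_C(x)}{|C|},\qquad r(C):=\frac{w(C)}{|C|^2},\qquad e(C):=\frac{D(C)}{r(C)}.
\]
The \emph{eccentricity} $e(C)$ measures how far $C$ is from the pivot, relative to its own width. By \eqref{eq:t2} and $\phi_C(x)\le w(C)$, we have $1\le e(C)\le n$. It can drop sharply only if many points are removed.

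\begin{claim}\label{cl:ecc}
Let $x\in C'\subseteq C$, $|C'|\ge2$, and $q:=|C|/|C'|$. Then $D(C)\le D(C')+2q\,r(C)$ and $e(C)\le3q^2e(C')$.
\end{claim}
\begin{proof}
Average $|xy|\le|xz|+|zy|$ over $y\in C$ and $z\in C'$, and use $w(C,C')\le2w(C)$. This gives the first bound. Dividing it by $r(C)\ge r(C')/q^2$ gives $e(C)\le q^2e(C')+2q\le3q^2e(C')$.
\end{proof}

\begin{lemma}\label{lem:progress}
Let $\eta:=\eps/14$. Let $A',B'$ be the free parts after a full round, of sizes $a',b'$. If $a'>(1-\eta)a$ and $b'>(1-\eta)b$, then $b'\ge2$ and $e(B')\ge6e(B)$.
\end{lemma}
\begin{proof}
We have $b'>b/2\ge1$. We show that $\phi_B(x)$ at most halves, while $w(B)$ drops by a large factor.

Every $y\in B\setminus B'$ has $\eps\phi_B(y)<m(y)\le6M$, by \eqref{eq:fixed} and \eqref{eq:full}. By \eqref{eq:t1}, $b|xy|\le\phi_B(y)+M\le7M/\eps$. There are fewer than $\eta b$ such points, so $\phi_{B'}(x)\ge M/2$.

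Let $t:=\lceil b/2\rceil$. Then $t\le b'\le b\le 2t$ and $t\le3b/4<a'$. Let $T$ be any $t$ non-pivots of $A'$, and let $S$ be the $t$ points of $B'$ with the largest $\phi_T$. Averaging \eqref{eq:t2} over $y\in T$, and then using the choice of $S$, we get
\[
w(B')\le\frac{b'}{t}\,w(B',T)\le4w(S,T).
\]

We next bound the margins. By \eqref{eq:fixed}, every non-pivot $y\in A'\cup B'$ has $m(y)\le5\eps\phi_B(y)$. For the pivot, any $y\in B'\setminus\{x\}$ gives $m(x)\le m(y)\le5\eps w(B)$. As $\sum_{y\in B}\phi_B(y)=2w(B)$, every subset of $S$ has total margin at most $15\eps w(B)$. Averaging $\phi_B(z)\le\phi_B(y)+b|yz|$ over $y\in S$ and summing over $z\in T$ gives $\sum_{z\in T}\phi_B(z)\le2w(B)+2w(S,T)$. So every subset of $T$ has total margin at most $10\eps w(B)+10\eps w(S,T)$.

Apply \eqref{eq:swap} to the subsets of $S$ and $T$ given by splittability. Since $\delta\le w(B)$,
\[
\kappa\,w(S,T)\le26\eps\,w(B)+10\eps\,w(S,T).
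\]
With $\kappa=10^4\eps$, this yields $w(S,T)\le w(B)/300$, and hence $w(B')\le w(B)/75$. Finally,
\[
e(B')=\frac{b'\phi_{B'}(x)}{w(B')}\ge\frac{75}{4}\cdot\frac{bM}{w(B)}\ge6e(B).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:rounds}
The decoder stops after $O(\eps^{-1}\log n)$ rounds.
\end{lemma}
\begin{proof}
Call a full round \emph{slow} if it satisfies the hypothesis of Lemma~\ref{lem:progress}, and \emph{fast} otherwise. The product $ab$ lies in $[1,n^2]$ and never increases, so there are $K\le2\eta^{-1}\ln n$ fast rounds.

Consider the first $\ell$ full rounds in which a given side is active. Let $C_1\supseteq\cdots\supseteq C_\ell$ be its free parts after Step 1 of these rounds, and let $q_i:=|C_i|/|C_{i+1}|$. Then $\prod_iq_i\le n$. Claim~\ref{cl:ecc} gives $e(C_{i+1})\ge e(C_i)/(3q_i^2)$. If the $i$th of these rounds is slow, we instead apply the claim to $C_{i+1}\subseteq B'$ and use Lemma~\ref{lem:progress}, which gives $e(C_{i+1})\ge2e(C_i)/q_i^2$. If $K'$ of the first $\ell-1$ rounds are slow, multiplying these bounds yields
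\[
n\ge e(C_\ell)/e(C_1)\ge2^{K'}3^{-K}n^{-2}.
\]
So $K'\le2K+3\log n$, and $\ell=O(\eps^{-1}\log n)$ for each of the two sides.
\end{proof}

\subsection{The Length of the Advice}
Each sketch is described in two parts. The first, called its \emph{frame}, gives a location and a scale. In a full round, let $r:=r(B)$. A frame is a pair $(o,\rho)$ with
\[
\rho=2^{-j}g(x)/b\ \text{ for an integer $j$},\qquad r/2<\rho\le r,\qquad o\in N_\rho,\qquad\phi_B(o)\le3br.
\]
A frame exists: the average of $\phi_B$ over $B$ is $2br$, and moving to the nearest net point adds at most $b\rho$. By \eqref{eq:full}, we have $|j-\log e(B)|\le3$.

\begin{lemma}\label{lem:frames}
The frames of all rounds can be described with $O(\Delta\eps^{-1}\log n)$ bits in total.
\end{lemma}
\begin{proof}
We treat the two sides separately and use the notation of Lemma~\ref{lem:rounds}. The first frame takes $O(\log n)$ bits, with $j$ in signed unary. Now let $C:=C_i$, $C':=C_{i+1}$, and $q:=q_i$. Unprimed symbols refer to $C$, and primed symbols to $C'$. The decoder knows $(o,\rho)$ and needs $(o',\rho')$. Let
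\[
\gamma=\gamma_i:=3q^2e'/e,
\]
which is at least 1 by Claim~\ref{cl:ecc}. We write $j'-j$ in signed unary. This takes $|\log(e'/e)|+O(1)=O(\log(2q\gamma))$ bits and determines $\rho'$.

We claim that $o'$ is within $8\gamma r'$ of $x$ or of $o$. By \eqref{eq:t1} applied to $C'$, and since $\phi_{C'}\le\phi_C$,
\[
|xo'|\le D'+3r'\le4e'r'\qquad\text{and}\qquad|oo'|\le3qr+3r'.
\]
If $e\le4q$, then $e'=\gamma e/(3q^2)\le2\gamma$, and the first bound proves the claim. Otherwise $D>4qr$, so $D'\ge D/2$ by Claim~\ref{cl:ecc}. Then
\[
\frac{r}{r'}=\frac{D}{D'}\cdot\frac{e'}{e}\le\frac{2\gamma}{3q^2},
\]
and the second bound proves the claim.

One bit says whether to use $x$ or $o$. The decoder sorts $N_{\rho'}$ by distance from that point. Since $r'<2\rho'$, \eqref{eq:pack} shows that $o'$ has rank at most $(64\gamma)^\Delta$. A self-delimiting code for the rank takes $O(\Delta\log(2\gamma))$ bits.

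The costs telescope, because $\prod_iq_i\le n$ and $\prod_i\gamma_i\le3^\ell n^2e(C_\ell)/e(C_1)\le3^\ell n^3$. The total is $O(\Delta(\ell+\log n))$ bits.
\end{proof}

\begin{lemma}\label{lem:sketch}
Given a frame, a sketch can be described with $O(\eps^{-2}\Delta^2\log^2(1/\eps))$ further bits.
\end{lemma}
\begin{proof}
By \eqref{eq:t2}, every $y\in X$ has $\phi_B(y)\ge br\ge b\rho$. By \eqref{eq:t1}, $b|oy|\le\phi_B(y)+3br\le4\phi_B(y)$. Together,
\begin{equation}\label{eq:lower}
b(\rho+|oy|)\le5\phi_B(y).
\end{equation}
Let $\theta:=\eps/100$, $R:=\rho/\theta$, and $\psi_z(y):=|yz|-|oz|$. Each $\psi_z$ is 1-Lipschitz and satisfies $|\psi_z(y)|\le|oy|$. Moreover $\phi_B=\phi_B(o)+\sum_{z\in B}\psi_z$.

For $z\in B$, let $\pi(z)$ be a nearest point of $N_{\theta\rho}$ if $|oz|\le R$, and let $\pi(z):=o$ otherwise. As $\phi_B(o)\le6b\rho$, the second case occurs at most $6\theta b$ times. So $\bar\psi:=\frac1b\sum_{z\in B}\psi_{\pi(z)}$ satisfies
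\[
\Big|\bar\psi(y)-\frac1b\sum_{z\in B}\psi_z(y)\Big|\le2\theta\rho+12\theta|oy|.
\]

Let $\hat\psi$ be the average of $\psi_{\pi(z)}$ over $p$ independent uniform samples $z\in B$. By Hoeffding's inequality, a fixed $y$ has $|\hat\psi(y)-\bar\psi(y)|\le\theta|oy|$ except with probability $2\exp(-p\theta^2/2)$. By \eqref{eq:pack}, at most $(20/\theta^3)^\Delta$ points of $N_{\theta\rho}$ lie within $5R/\theta$ of $o$. So for some $p=O(\theta^{-2}\Delta\log(1/\theta))$, there is a sample for which the bound holds at all these net points. Fix such a sample. Then
\[
|\hat\psi(y)-\bar\psi(y)|\le3\theta\rho+\theta|oy|\qquad\text{for all }y\in X.
\]
For $|oy|\le4R/\theta$, this follows by moving $y$ to its nearest net point. For $|oy|>4R/\theta$, it holds because every $\pi(z)$ is within $2R$ of $o$, so that all values $\psi_{\pi(z)}(y)$ lie in $[|oy|-4R,|oy|]$.

Let $c$ be $\phi_B(o)/b$ rounded down to a multiple of $\theta\rho$, and let $f:=b(c+\hat\psi)$. Adding the errors and using \eqref{eq:lower}, we obtain $|f(y)-\phi_B(y)|\le13\theta b(\rho+|oy|)\le\eps\phi_B(y)$. Given the frame, there are at most $6/\theta+1$ choices for $c$, and at most $(8/\theta^2)^\Delta+1$ choices for each of the $p$ points $\pi(z)$.
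\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
By Lemmas~\ref{lem:rounds}, \ref{lem:frames}, and~\ref{lem:sketch}, the decoder recovers $(A^*,B^*)$ from
\[
O(\eps^{-3}\Delta^2\log^2(1/\eps)\log n)
\]
bits of advice. Run it on every string of this length and list the cuts that it outputs. A run is discarded if it exhausts its string or meets an impossible instruction. Each full round reads at least one bit, so a run takes a number of operations polynomial in $n$ and the advice length. For rational inputs, all numbers have size polynomial in the input and advice lengths, since the exponents $j$ are given in unary.
\end{proof}

\section{A Quasi-Polynomial runtime Algorithm for $k$-min-sum}\label{sec:k}
Theorem~\ref{thm:k} follows from Lemma~\ref{lem:split} and the next statement.

\begin{theorem}
In a $\kappa$-splittable metric, $k$-min-sum can be solved with $n^{O(k^6\kappa^{-2}\log^2n)}$ arithmetic operations and comparisons. For rational inputs, the numbers involved have polynomial size.
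\end{theorem}
\begin{proof}
Fix an optimal clustering $C_1,\ldots,C_k$, and in this proof let $\eps:=\kappa/(200k^2)$. The decoder keeps a label in $[k]$ for each point, initially 1. Let $Z$ be the set of wrongly labeled points. We show that $O(\eps^{-2}\log^2n)$ bits of advice suffice to shrink $Z$ by a factor of $1-1/(4k^2)$. After $O(k^2\log n)$ such rounds $Z$ is empty, and trying all advice strings proves the theorem.

Choose $i\ne j$ such that the set $S$ of points of $C_j$ with label $i$ has size $s\ge|Z|/k^2$. Let $U:=\frac12(\phi_{C_i}-\phi_{C_j})$. Since $(C_i,C_j)$ is a maximum cut of $C_i\cup C_j$, we have $U\ge0$ on $C_j$ and $U\le0$ on $C_i$. As in \eqref{eq:swap},
\begin{equation}\label{eq:swapk}
\gain(S',T')\le\sum_{y\in S'\cup T'}|U(y)|\qquad\text{for all }S'\subseteq C_j,\ T'\subseteq C_i.
\end{equation}
Let $o\in X$ and $\rho$ be the center and radius of a smallest ball containing more than $s/2$ points of $S$.

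\paragraph{Estimating $U$.} We can write $U(y)=U_0(y)+\sum_{z\in Z}c_z|yz|$, where $U_0$ is computed from the current labels and $c_z\in\{0,\pm\frac12,\pm1\}$. Obtain $\hat U$ by replacing the sum with $|Z|$ times the average of $O(\eps^{-2}\log n)$ uniformly sampled terms. Each $c_z(|yz|-|oz|)$ is at most $|oy|$ in absolute value. By Hoeffding's inequality and a union bound, some sample satisfies
\[
|\hat U(y)-\xi-U(y)|\le\lambda|oy|\quad\text{for all }y\in X,\qquad\text{where }\xi:=\hat U(o)-U(o),\ \lambda:=\eps|Z|.
\]
Define
\[
P^-:=\{y:\hat U(y)-\lambda|oy|>\xi\},\qquad P^+:=\{y:\hat U(y)+\lambda|oy|\ge\xi\}.
\]
Then $P^-\cap C_i=\emptyset$ and $C_j\subseteq P^+$, and $|U(y)|\le2\lambda|oy|$ on $P^+\setminus P^-$. The advice gives $i$, $j$, $o$, $|Z|$, the sample with its coefficients, a choice of $P\in\{P^-,P^+\}$, and $|P|$. The decoder recovers $P$ by sorting, without knowing $\xi$. It changes the label $i$ to $j$ on all points of $P$ that have it.

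If $|S\cap P^-|\ge s/4$, we choose $P^-$. This corrects at least $s/4$ labels and spoils none. Otherwise we choose $P^+$, which corrects all of $S$ and spoils at most $|C_i\cap P^+|$ labels. It remains to show that $|C_i\cap P^+|\le s/2$ in this case.

\paragraph{Few labels are spoiled.} Suppose not, and take $T\subseteq C_i\cap P^+$ of size $t:=\lfloor s/2\rfloor+1$. The set $S_1:=S\setminus P^-$ has more than $3s/4$ points, hence at least $t$. Note that $S_1\cup T\subseteq P^+\setminus P^-$.

Let $y\in X$. At most $s/2$ points of $S$ are at distance less than $\rho$ from $y$, so $\phi_{S_1}(y)\ge s\rho/4$. More than $s/4$ points of $S_1$ are within $\rho$ of $o$, so $\phi_{S_1}(y)\ge s(|oy|-\rho)/4$. Adding these gives $s|oy|\le8\phi_{S_1}(y)$, and then \eqref{eq:t1} gives $\phi_{S_1}(o)\le9\phi_{S_1}(y)$. Summing both inequalities over $y\in T$ and writing $W:=w(S_1,T)>0$, we get
\[
\sum_{y\in S_1\cup T}|oy|\le\frac{9W}{t}+\frac{8W}{s}\le\frac{26W}{s}.
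\]
The $t$ points of $S_1$ with the largest $\phi_T$ form a set $S_2$ with $w(S_2,T)\ge W/2$. Splittability for $(S_2,T)$ and \eqref{eq:swapk} now give
\[
\frac{\kappa W}{2}\le2\lambda\cdot\frac{26W}{s}\le52\eps k^2W=0.26\,\kappa W,
\]
a contradiction.
\end{proof}

\appendix
\section{Low-Dimensional Metrics are Splittable}\label{app:split}
Here we prove Lemma~\ref{lem:split}. Fix disjoint sets $S,T$ of size $t\ge1$, and let $r:=w(S,T)/t^2$.

\paragraph{Notations.} Extend $w(\cdot,\cdot)$ bilinearly to weight functions. For $\alpha:S\to[0,1]$ and $\beta:T\to[0,1]$, let
\[
\gain(\alpha,\beta):=w(\alpha,\beta)-\tfrac12w(\alpha,\alpha)-\tfrac12w(\beta,\beta).
\]
This is the expectation of $\gain(S',T')$ when each point is kept independently with probability equal to its weight. So it is enough to find weights with $\gain(\alpha,\beta)\ge\kappa t^2r$.

Averaging \eqref{eq:t2} over $y\in T$ gives $w(S)\le w(S,T)$. The average of $\phi_{S\cup T}$ over $S$ is therefore at most $3tr$. Fix a point $o$ with $\phi_{S\cup T}(o)\le3tr$, and let $R:=1000r$. Let $Y$ be the set of points of $S\cup T$ farther than $R$ from $o$, so that $|Y|\le0.003t$. Let $S_0:=S\setminus Y$ and $T_0:=T\setminus Y$.

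\begin{claim}
Either some weights have $\gain(\alpha,\beta)\ge t^2r/1600$, or $w(S_0,T_0)\ge t^2r/2$.
\end{claim}
\begin{proof}
Charge each pair of $S\times T$ that meets $Y$ to its endpoint farther from $o$. This gives $w(S,T)\le w(S_0,T_0)+2t\phi_Y(o)$. If the second alternative fails, then $\phi_Y(o)\ge tr/4$. By symmetry, assume that $Y':=Y\cap T$ has $Q:=\phi_{Y'}(o)\ge tr/8$. Then $\phi_S(o)\le24Q$.

Let $\alpha:=1/48$ on $S$, and let $\beta$ be the indicator of $Y'$. The triangle inequality gives $w(S,Y')\ge tQ-24Q|Y'|$, and \eqref{eq:t2} gives $w(S)\le24tQ$ and $w(Y')\le|Y'|Q$. Hence
\[
\gain(\alpha,\beta)\ge Q\Big(\frac t{48}-\frac{|Y'|}2-\frac t{96}-|Y'|\Big)\ge\frac{Qt}{200}\ge\frac{t^2r}{1600}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
By the claim, we may assume that $w(S_0,T_0)\ge t^2r/2$.

\paragraph{Doubling metrics.} Call a pair in $S_0\times T_0$ \emph{long} if its distance is at least $r/4$. Long pairs contribute at least $t^2r/4$ in total and at most $2R$ each, so there are at least $t^2/8000$ of them. Partition the ball of radius $R$ around $o$ into at most $J:=2^{15\Delta}$ cells of diameter at most $r/16$. Some ordered pair of cells contains at least $t^2/(8000J^2)$ long pairs. Let $S_1$ be the part of $S_0$ in the first cell, and $T_1$ the part of $T_0$ in the second. Each has at least $\mu:=t/(8000J^2)$ points, and all distances between them are at least $r/8$. Spread total weight $\mu$ uniformly over each. Then
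\[
\gain(\alpha,\beta)\ge\mu^2\Big(\frac r8-\frac r{16}\Big)=2^{-O(\Delta)}t^2r.
\]

\paragraph{Euclidean space.} We first find two pieces whose centroids are far apart. For independent uniform $y\in S_0$ and $z\in T_0$, we have $\mathbb{E}\|y-z\|\ge r/2$. So some coordinate $i$ has $\mathbb{E}|y_i-z_i|\ge r/(2d)$. Split $S_0$ by this coordinate into a lower and an upper half, sharing the middle point equally if $|S_0|$ is odd. Let $y^-\le y^0\le y^+$ be the mean of the lower half, a median, and the mean of the upper half in this coordinate. Define $z^-\le z^0\le z^+$ in the same way for $T_0$, and let $\Gamma:=\max(y^+-z^-,\,z^+-y^-)$. Then
\[
\frac r{2d}\le\mathbb{E}|y_i-z_i|\le\frac{y^+-y^-}2+|y^0-z^0|+\frac{z^+-z^-}2\le2\Gamma.
\]
Let $\alpha$ and $\beta$ be the two halves that attain $\Gamma$, each scaled down to total weight $t/4$. The signed weight $\sigma:=\alpha-\beta$ sums to zero, and $v:=\sum_y\sigma(y)y$ has $\|v\|\ge tr/(16d)$. Note that $2\|v\|^2/t$ is exactly the amount by which separating $\alpha$ from $\beta$ lowers the sum of squared distances to the centroids.

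We now bound the gain in terms of $\|v\|^2$, using the classical formula for the energy distance on a line (see \cite{SR13}). For a unit vector $u$ and $\tau\in\mathbb{R}$, let $I_y(\tau)$ be the indicator of $\langle y,u\rangle\le\tau$, and let $F_u:=\sum_y\sigma(y)I_y$. This function vanishes outside an interval of length $2R$, and its integral is $-\langle v,u\rangle$. Since $|\langle y-z,u\rangle|=\int(I_y-I_z)^2$ and $\sigma$ sums to zero,
\[
-\frac12\sum_{y,z}\sigma(y)\sigma(z)|\langle y-z,u\rangle|=\int F_u^2\ge\frac{\langle v,u\rangle^2}{2R},
\]
where the last step is Cauchy--Schwarz. For a uniformly random unit vector $u$, we have $\mathbb{E}\langle v,u\rangle^2=\|v\|^2/d$, and $\|y-z\|=c_d\,\mathbb{E}|\langle y-z,u\rangle|$ for a constant $c_d\ge1$. Therefore
\[
\gain(\alpha,\beta)=-\frac12\sum_{y,z}\sigma(y)\sigma(z)\|y-z\|\ge\frac{\|v\|^2}{2Rd}\ge\frac{t^2r}{10^6d^3}.\qedhere
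\]
\end{proof}

\end{document}
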